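\documentclass[11pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ \emph{#1}}

\title{A Sharp-Constant Fernique Bracket\\ for the Supremum of Every Isotropic Gaussian Field on a Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For an isotropic Gaussian field $X$ on the sphere $\Sph^n$, $n\ge2$, with standard deviation $\sigma$ and arbitrary covariance, we prove that
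\[
\big|\E\sup X-\sqrt n\,\cP(D)\big|\le\varepsilon\sqrt n\,\cP(D)+C(\varepsilon)\,\sigma\qquad\text{for every }\varepsilon>0 .
\]
Here $\cP(D)$ is an explicit one-dimensional variational functional of the variogram $D$, and $C(\varepsilon)$ depends neither on the field nor on the dimension. The Dudley--Fernique theorem, which gives $\E\sup X$ up to a constant factor, thus becomes an asymptotic equality whenever $\E\sup X/\sigma\to\infty$. No smoothness, positivity or decay of the covariance is assumed. The functional reduces to the Crisanti--Sommers formula for spherical spin glasses, and to a concave-hull formula for fields with many scales. As applications we obtain the supremum of the Kostlan--Shub--Smale field and of random spherical harmonics in all joint limits of degree and dimension, and a closed form for fractional Brownian fields.
\end{abstract}

\section{Introduction}

Let $X$ be a centered, mean-square continuous Gaussian field on the unit sphere $\Sph^n\subset\mathbb R^{n+1}$, $n\ge2$, whose increments are isotropic:
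\[
\tfrac12\,\E\big(X(s)-X(t)\big)^2=D(r),\qquad r=1-\langle s,t\rangle\in[0,2].
\]
The Kostlan--Shub--Smale (KSS) field of degree $k$, with $D(r)=1-(1-r)^k$, is one example. Others are mixed spherical spin glasses, random spherical harmonics, regularized log-correlated fields and fractional Brownian fields. Our question is the size of $\sup X$, with the right constant.

For the KSS field, Aza\"is, Dalmao and De Castro \cite{ADD} bracket $\PP\{\sup X>u\}$ at every finite degree and dimension. Their explicit bracket becomes informative far in the tail, and it rests on the smoothness and the algebra of that field. The level at which the probability falls from one to zero is $\E\sup X$. For a general covariance this level has been known only up to a constant factor, by the theorems of Dudley \cite{Dud} and Fernique \cite{Fer}.

We remove that factor. Theorem~\ref{thm:main} gives one formula for all covariances and all dimensions, with an error that is negligible as soon as the supremum is large compared with the standard deviation. Theorem~\ref{thm:spec} evaluates the formula in closed form from the power spectrum, up to an error of order $\sigma\sqrt n$. Section~\ref{sec:ex} treats the examples of Table~\ref{tab}.

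\subsection{The functional and the power spectrum}

Subtracting from $X$ its average over the sphere changes neither $D$ nor $\E\sup X$, so we assume that this average is zero. By Schoenberg's theorem \cite{Sch},
\begin{equation}\label{eq:spec}
\E X(s)X(t)=\sum_{\ell\ge1}a_\ell P_\ell(\langle s,t\rangle),\qquad D(r)=\sum_{\ell\ge1}a_\ell\big(1-P_\ell(1-r)\big),\qquad \sigma^2:=\sum_{\ell\ge1}a_\ell\in(0,\infty),
\end{equation}
where $a_\ell\ge0$ and $P_\ell$ is the Gegenbauer polynomial of $\Sph^n$ with $P_\ell(1)=1$. In law, $X$ is a sum of independent random spherical harmonics of degree $\ell$ and variance $a_\ell$. We use a separable measurable version, so $\E\sup X$ is the supremum of $\E\max_FX$ over finite sets $F$.

For a measure $\nu$ on $(0,1]$ with $0<\int r\dd\nu<\infty$, of possibly infinite mass, put $\chi_\nu(u):=\int\min(u,r)\,\nu(\mathrm dr)$. For any measurable $D\ge0$ on $(0,1]$ define
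\begin{equation}\label{eq:P}
\cP(D):=\inf_\nu\ \frac12\Big(\int D\dd\nu+\int_0^1\frac{\mathrm du}{\chi_\nu(u)}\Big).
\end{equation}
This functional does not involve $n$. It is nondecreasing in $D$, and $\cP(cD)=\sqrt c\,\cP(D)$.

The second functional is read off the spectrum. Give the degree $\ell$ the \emph{frequency} $p_\ell$, and define the spectral measure $\mu$ on the logarithmic scale:
\[
p_\ell:=P_\ell'(1)=\frac{\ell(\ell+n-1)}{n}\ \ge\ \ell,\qquad \mu:=\sum_{\ell\ge1}a_\ell\,\delta_{\log p_\ell}.
\]
Let $\widehat M$ be the least concave majorant on $[0,\infty)$ of $M(h):=\mu([0,h])$, and put
\begin{equation}\label{eq:G}
\cG=\cG(\mu):=\int_0^\infty\sqrt{\widehat M'(h)}\dd h .
\end{equation}

\begin{table}[ht]
\centering\small\renewcommand{\arraystretch}{1.5}
\begin{tabular}{lll}
\toprule
\textbf{Field} & \textbf{Limit} & \textbf{Equivalent of $\E\sup X$}\\
\midrule
Any isotropic field & $\E\sup X/\sigma\to\infty$ & $\sqrt n\,\cP(D)$\\
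Any isotropic field & $\cG/\sigma\to\infty$ & $\sqrt n\,\cG$\\
KSS field of degree $k\ge3$ & $n+k\to\infty$ & $\sqrt n\,E_0(k)$\\
Spherical harmonic of degree $\ell$ & $\ell\to\infty$, any $n$ & $\sqrt{n\log p_\ell}$\\
L\'evy's Brownian motion & $n\to\infty$ & $(27/2)^{1/4}\sqrt n$\\
\bottomrule
\end{tabular}
\caption{Consequences of Theorems~\ref{thm:main} and~\ref{thm:spec}. $E_0(k)$ is the ground-state energy of the spherical $k$-spin model.}\label{tab}
\end{table}

\subsection{The main result}

\begin{theorem}[Sharp-constant bracket]\label{thm:main}
For every $\varepsilon\in(0,1)$ there is a constant $C(\varepsilon)$ such that, for every $n\ge2$ and every field as in \eqref{eq:spec},
\[
(1-\varepsilon)\sqrt n\,\cP(D)-C(\varepsilon)\,\sigma\ \le\ \E\sup_{\Sph^n}X\ \le\ (1+\varepsilon)\sqrt n\,\cP(D)+C(\varepsilon)\,\sigma .
\]
Moreover $\sigma\le\sqrt{10}\,\cP(D)$.
\end{theorem}

Hence $\E\sup X\sim\sqrt n\,\cP(D)$ along every sequence of bounded fields with $\E\sup X/\sigma\to\infty$. In particular this holds as $n\to\infty$, \emph{uniformly over all covariances}. By Gaussian concentration the theorem also locates the supremum itself: if $\cP(D)<\infty$, then for all $x\ge0$,
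\[
\PP\Big\{\big|\sup X-\sqrt n\,\cP(D)\big|>\varepsilon\sqrt n\,\cP(D)+(C(\varepsilon)+x)\,\sigma\Big\}\le2e^{-x^2/2}.
\]

\begin{theorem}[Spectral bracket]\label{thm:spec}
For every $\delta\in(0,1)$ there is a constant $K_\delta\ge1$ such that, for every $n\ge2$ and every field as in \eqref{eq:spec}, both $n^{-1/2}\E\sup X$ and $\cP(D)$ lie between $(1-\delta)\cG-K_\delta\sigma$ and $(1+\delta)\cG+K_\delta\sigma$.
\end{theorem}

\begin{remark}
The term $C(\varepsilon)\sigma$ is necessary: for a standard linear field on $\Sph^2$, $\E\sup X=2\sqrt{2/\pi}$ and $\sqrt n\,\cP(D)=\sqrt2$. Theorem~\ref{thm:spec} fails on the circle, where the supremum of a single harmonic does not grow with its degree. Two limitations should be noted. The constant $C(\varepsilon)$ is not explicit, because we use the Parisi formula without a rate. We also do not determine the exact exponent of $\PP\{\sup X>u\}$ above the mean.
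\end{remark}

\paragraph{Strategy.} The covariance may change with $n$ and may have any number of active scales. A component of negligible variance can then carry a fixed fraction of the supremum, so the field cannot be approximated by a fixed spin glass. We first compare $X$ with a tree model, in a way that is uniform in $n$ (Section~\ref{sec:multi}). The input is a dimension-free estimate showing that a harmonic decorrelates at $r\asymp1/p_\ell$. The comparison costs $K_\delta\sigma\sqrt n$, which settles bounded $n$ and also the case $\cG\gg\sigma$.

In the remaining case, a pigeonhole argument finds a wide band of frequencies that contributes almost nothing (Section~\ref{sec:proof}). Below the band the degrees are bounded, and the Parisi formula applies uniformly. Above it the variance is so small that the error of the tree comparison is negligible. We show that the two contributions add, both for $\E\sup X$ and for $\cP$.

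\subsection{Related work}

Dudley's entropy integral \cite{Dud} is of the order of $\E\sup X$ for stationary fields by Fernique's theorem \cite{Fer}; see \cite{MP} for random Fourier series and \cite{Tal87} for general Gaussian processes. These results, like the recent information-theoretic proofs \cite{Liu,Zad}, hold up to universal constants. For a fixed field on a fixed sphere, tail asymptotics as $u\to\infty$ are given in \cite{CX}.

Sharp constants were known in two settings. The first is a fixed covariance $\xi(\langle s,t\rangle)$, with $\xi$ a power series with nonnegative, rapidly decaying coefficients, and $n\to\infty$. There the formula of Crisanti and Sommers \cite{CrS} was proved by Talagrand \cite{Tal06} and Chen \cite{Chen}, and at zero temperature by Chen and Sen \cite{CS} and Jagannath and Tobasco \cite{JT}; Huang and Sellke \cite{HS} give a constructive proof. We use this result, and \eqref{eq:P} is its functional rewritten so that it makes sense for any variogram. Euclidean analogues were predicted by Fyodorov and Sommers \cite{FS}, and studied for a fixed covariance by Klimovsky \cite{Kli}.

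The second setting is hierarchical. The concave hull in \eqref{eq:G} is that of the generalized random energy model \cite{DG,CCP,BK}, and it also governs particular fields with logarithmic correlations \cite{AZ,Kis}. Fyodorov and Bouchaud \cite{FB} argued non-rigorously that multiscale logarithmic landscapes have this structure in every dimension. The tree arguments of Section~\ref{sec:multi} follow this line of work. What is new here is that the covariance is arbitrary, that the estimates are uniform in the dimension, and that a single formula covers both settings and everything between them.

\section{The two functionals and the harmonics}

We use two standard facts \cite{AT}. The Sudakov--Fernique inequality says that a centered Gaussian process with larger increment variances has a larger expected supremum. Gaussian concentration says that, for a centered bounded process $Y$ with variance at most $v$,
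\begin{equation}\label{eq:conc}
\lambda^{-1}\log\E e^{\lambda\sup Y}\le\E\sup Y+\lambda v/2\qquad(\lambda>0).
\end{equation}

\subsection{Concave variograms and the Parisi formula}

Let $\mathcal C$ be the set of positive, concave, nondecreasing functions on $(0,1]$.

\begin{lemma}[Concave variograms]\label{lem:concave}
If $D(r)=\int\min(u,r)\,\varrho(\mathrm du)$ for a measure $\varrho$ on $(0,1]$, then
\begin{equation}\label{eq:Pconc}
\cP(D)=\inf_{\chi\in\mathcal C}\ \frac12\Big(\int\chi\dd\varrho+\int_0^1\frac{\mathrm du}{\chi(u)}\Big).
\end{equation}
On such functions $\cP$ is subadditive. For $D(r)=r$, $\cP(D)=1$.
\end{lemma}

\begin{proof}
By Fubini's theorem, $\int D\dd\nu=\int\chi_\nu\dd\varrho$. The functions $\chi_\nu$ are exactly the $\chi\in\mathcal C$ with $\chi(0+)=0$, through $\nu([u,1])=\chi'(u-)$. Any $\chi\in\mathcal C$ can be replaced by $\min(\chi,R\sqrt u)$, which vanishes at $0$, does not increase the first integral, and adds at most $2/R$ to the second. Letting $R\to\infty$ gives \eqref{eq:Pconc}.

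For subadditivity, test $\varrho_1+\varrho_2$ with $\chi=\min(\chi_1,\chi_2)$ and use $1/\chi\le1/\chi_1+1/\chi_2$. For $D(r)=r$ we have $\varrho=\delta_1$, and $\chi(1)+\int\mathrm du/\chi\ge2$ with equality at $\chi\equiv1$.
\end{proof}

For a polynomial $\xi(q)=\sum_{\ell=1}^La_\ell q^\ell$ with $a_\ell\ge0$, put $D_\xi(r):=\xi(1)-\xi(1-r)$. Lemma~\ref{lem:concave} applies, with
\[
\varrho_\xi:=\xi''(1-u)\dd u+\xi'(0)\,\delta_1,\qquad\text{of total mass }\xi'(1).
\]

\begin{theorem}[Parisi formula at zero temperature {\cite[Theorem~1]{CS}}]\label{thm:parisi}
Fix such a polynomial $\xi$, and let $Y_n$ be the centered Gaussian field on $\Sph^n$ with covariance $\xi(\langle s,t\rangle)$. Then $n^{-1/2}\E\sup Y_n\to\cP(D_\xi)$ as $n\to\infty$.
\end{theorem}

In \cite{CS} the limit is written as the infimum \eqref{eq:Pconc} over $\chi(u)=L_0-\int_0^{1-u}\gamma$, with $\gamma\ge0$ nondecreasing and $L_0>\int_0^1\gamma$. These are the $\chi\in\mathcal C$ with $\chi(0+)>0$, and adding a small constant to $\chi$ shows that this restriction does not change the infimum. The linear term appears there as a deterministic field of strength $\sqrt{a_1}$. This is equivalent, by rotation invariance and concentration of the norm of a Gaussian vector.

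\subsection{The spectral functional}

In this subsection $\mu$ is any measure on $[0,\infty)$ of mass $\sigma^2$, carried by a set that is finite in bounded intervals. For $t\ge0$, let $\mu^t$ be the image of $\mu|_{[t,\infty)}$ under $h\mapsto h-t$.

\begin{lemma}[Variational form of $\cG$]\label{lem:G}
We have
\begin{equation}\label{eq:Gvar}
\cG(\mu)=\min_\alpha\ \frac12\Big(\int\alpha\dd\mu+\int_0^\infty\frac{\mathrm dh}{\alpha(h)}\Big)
\end{equation}
over nondecreasing $\alpha:[0,\infty)\to[0,\infty]$, and there is a minimizer with $\alpha(0)=0$. Consequently $\cG$ is nondecreasing in $\mu$, and for $h,t\ge0$,
\begin{equation}\label{eq:Gprop}
h\,\mu([h,\infty))\le\cG(\mu)^2,\qquad\cG(\mu)\le\cG(\mu^t)+\sigma\sqrt t .
\end{equation}
\end{lemma}

\begin{proof}
Write $m=\widehat M'$. Since $M\le\widehat M\le\sigma^2$,
\begin{equation}\label{eq:tails}
\int_h^\infty m=\sigma^2-\widehat M(h)\le\mu((h,\infty)).
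\end{equation}
Hence $\int\alpha\dd\mu\ge\int\alpha m$ for nondecreasing $\alpha$, and $\frac12(\alpha m+1/\alpha)\ge\sqrt m$ gives ``$\le$'' in \eqref{eq:Gvar}.

The function $\widehat M$ is piecewise linear and equals $M$ at its vertices $0=x_0<x_1<\cdots$. Its slope on $(x_{i-1},x_i]$ is therefore $m_i=\mu((x_{i-1},x_i])/(x_i-x_{i-1})$. Equality in \eqref{eq:Gvar} holds for $\alpha(0)=0$, $\alpha=m_i^{-1/2}$ on $(x_{i-1},x_i]$, and $\alpha=\infty$ beyond the support of $\mu$.

The cost of any $\alpha$ is at least $\frac12\big(\alpha(h)\mu([h,\infty))+h/\alpha(h)\big)$, which gives the first bound in \eqref{eq:Gprop}. For the second, let $\alpha$ be optimal for $\mu^t$ and put $A=\sqrt t/\sigma$. Test $\mu$ with the function equal to $A$ on $[0,t)$ and to $\max(A,\alpha(h-t))$ on $[t,\infty)$. The extra cost is at most $\frac12(A\sigma^2+t/A)=\sigma\sqrt t$.
\end{proof}

\subsection{Dimension-free estimates for one harmonic}

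\begin{lemma}[Decorrelation scale]\label{lem:geg}
For every $\delta\in(0,1)$ there are $\kappa=\kappa(\delta)\ge1$ and $n_1(\delta)$ such that, for all $n\ge2$, $\ell\ge1$ and $r\in(0,1]$, with $p=p_\ell$:
\begin{itemize}
\item[(i)] $r/10\le1-P_\ell(1-r)\le\min(pr,2)$, and the upper bound holds for all $r\le2$;
\item[(ii)] $|P_\ell(1-r)|\le\delta$ if $pr\ge\kappa$;
\item[(iii)] $1-P_\ell(1-r)\ge(1-\delta)\min(1,pr/\kappa)$ if $p\ge\kappa$;
\item[(iv)] $P_\ell(1-r)\ge-\delta$ if $p\ge2\kappa$ and $n\ge n_1$.
\end{itemize}
\end{lemma}

The proof is in Appendix~\ref{app}. By (i), $D(r)\ge\sigma^2r/10$ on $(0,1]$. Lemma~\ref{lem:concave} then gives $\sigma\le\sqrt{10}\,\cP(D)$, the last assertion of Theorem~\ref{thm:main}.

\section{The tree comparison and the proof of Theorem~\ref{thm:spec}}\label{sec:multi}

\subsection{The supremum}

\begin{proposition}[Upper bound]\label{prop:up}
For every $B\ge8$,
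\[
n^{-1/2}\E\sup X\le\big(1+4/\sqrt B\big)\big(\cG+\sigma\sqrt B\big).
\]
\end{proposition}

\begin{proof}
On a finite set, $X$ is the $L^2$ limit of its truncations in $\ell$, and truncation does not increase $\cG$ or $\sigma$. We may thus assume that the spectrum is finite.

Write $X=Y_1+\dots+Y_J$, where $Y_j$ collects the harmonics with $\log p_\ell\in[(j-1)B,jB)$ and has variance $v_j$, and $v_J>0$. Let $\alpha$ be optimal in \eqref{eq:Gvar}, and put
\[
\alpha_j:=\max\big(\alpha((j-1)B),\sqrt B/\sigma\big),\qquad\lambda_j:=\sqrt n\,\alpha_j .
\]
These numbers are finite and nondecreasing in $j$. By monotonicity of $\alpha$,
\begin{equation}\label{eq:discrete}
\frac12\sum_j\Big(\alpha_jv_j+\frac B{\alpha_j}\Big)\le\cG+\sigma\sqrt B .
\end{equation}

\step{One block on a small cap.} Let $C_0=\Sph^n$, and for $j\ge1$ let $C_j$ be a cap of geodesic radius $e^{-jB/2}$. By Lemma~\ref{lem:geg}(i), the increments of $Y_j$ are dominated by those of $(v_je^{jB})^{1/2}\langle g,\cdot\rangle$, where $g$ is a standard Gaussian vector of $\mathbb R^{n+1}$. Hence $\E\sup_{C_j}Y_j\le\sqrt{v_j}\,\E|g|\le\sqrt{2nv_j}$.

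\step{Recursion.} Put
\[
\Psi_j:=\lambda_j^{-1}\log\E\exp\Big(\lambda_j\sup_{C_{j-1}}\sum_{i\ge j}Y_i\Big),\qquad\Psi_{J+1}:=0 .
\]
By Lemma~\ref{lem:caps}, $C_{j-1}$ is covered by at most $e^{n(B/2+3)}$ rotated copies of $C_j$. Bound the maximum of the exponentials over these copies by their sum. On each copy, separate $Y_j$ from the independent field $\sum_{i>j}Y_i$. Apply \eqref{eq:conc} to the former, and Jensen's inequality with $\lambda_j\le\lambda_{j+1}$ to the latter. This gives
\[
\Psi_j\le\frac{n(B/2+3)}{\lambda_j}+\sqrt{2nv_j}+\frac{\lambda_jv_j}2+\Psi_{j+1}.
\]
Since $\sqrt{2v_j}\le\sqrt{2/B}\cdot\frac12(\alpha_jv_j+B/\alpha_j)$, summing over $j$ yields
\[
n^{-1/2}\E\sup X\le n^{-1/2}\Psi_1\le\Big(1+\frac6B+\sqrt{\frac2B}\Big)\,\frac12\sum_j\Big(\alpha_jv_j+\frac B{\alpha_j}\Big).
\]
We conclude by \eqref{eq:discrete}.
\end{proof}

\begin{proposition}[Lower bound]\label{prop:low}
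For every $\delta\in(0,1)$ there is $B=B(\delta)$ such that
\[
n^{-1/2}\E\sup X\ge(1-\delta)^2\big(\cG-\sigma\sqrt{2B}\big).
\]
\end{proposition}

\begin{proof}
Take $B\ge\max(\log(4\kappa),6/\delta)$, and put $N:=\lceil e^{n(B/2-3)}\rceil$. Enlarge $B$, independently of $n\ge2$, so that the expected maximum of $N$ independent standard Gaussian variables is at least $(1-\delta)\sqrt{2\log N}$.

\step{A tree of caps.} Let $\rho_j:=\frac\pi4e^{-jB/2}$, and start from a cap of radius $\rho_0$. By Lemma~\ref{lem:caps}, a cap of radius $\rho_{j-1}/2$ contains $N$ points at mutual distance at least $3\rho_j$. So every cap of radius $\rho_{j-1}$ contains $N$ caps of radius $\rho_j$ at mutual distance at least $\rho_j$. Iterate $J$ times, and call \emph{leaves} the centers of the last caps.

Two leaves whose ancestors first differ at level $j$ are at an angle $\theta\in[\rho_j,\pi/2]$. They therefore satisfy $1\ge r\ge4\theta^2/\pi^2\ge e^{-jB}/4$. By Lemma~\ref{lem:geg}(ii) and \eqref{eq:tails},
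\[
D(r)\ge(1-\delta)\,\mu\big([(j+1)B,\infty)\big)\ge(1-\delta)\sum_{i\ge j}w_i,\qquad w_i:=\int_{(i+1)B}^{(i+2)B}\widehat M' .
\]

\step{Comparison.} Attach independent $N(0,(1-\delta)w_j)$ variables to the caps of level $j$, and let $Z$ be their sum along the ancestors of a leaf. The increments of $Z$ are dominated by those of $X$. Choosing the best child at each level gives
\[
\E\sup X\ge\E\max Z\ge(1-\delta)^{3/2}\sqrt{n(B-6)}\sum_{j\le J}\sqrt{w_j}\ge(1-\delta)^2\sqrt n\sum_{j\le J}\sqrt{Bw_j}.
\]
Let $J\to\infty$. By the Cauchy--Schwarz inequality,
\[
\sum_{j\ge1}\sqrt{Bw_j}\ge\int_{2B}^\infty\sqrt{\widehat M'}\ge\cG-\sigma\sqrt{2B}.\qedhere
\]
\end{proof}

\subsection{The functional}

We also need the concave function
\[
\widehat D(r):=\sum_\ell a_\ell\min(1,p_\ell r),
\]
which is of the form in Lemma~\ref{lem:concave}, with $\varrho=\sum_\ell a_\ell p_\ell\,\delta_{1/p_\ell}$.

\begin{proposition}[Bracket for $\cP$]\label{prop:P}
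Let $\delta\in(0,1)$ and $\kappa=\kappa(\delta)$.
\begin{itemize}
\item[(i)] For every $\nu$ and every $u_*\in(0,1]$,
\[
\frac12\Big(\int D\dd\nu+\int_0^{u_*}\frac{\mathrm du}{\chi_\nu(u)}\Big)\ge(1-\delta)\,\cG-\sigma\sqrt{\log(\kappa/u_*)}.
\]
\item[(ii)] Both $\cP(D)$ and $\cP(\widehat D)$ are at most $(1+2\delta)\cG+\big(4+(1+\log\kappa)/\delta\big)\sigma$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $t:=\log\kappa$.

\step{Proof of (i).} The function
\[
\alpha_\nu(h):=e^h\chi_\nu(e^{-h})=\int\min(1,e^hr)\,\nu(\mathrm dr)
\]
is nondecreasing. With $h_*:=\log(1/u_*)$ we have $\int_0^{u_*}\mathrm du/\chi_\nu=\int_{h_*}^\infty\mathrm dh/\alpha_\nu$. Lemma~\ref{lem:geg}(iii) gives
\[
\int D\dd\nu\ge(1-\delta)\sum_{\ell:\ \log p_\ell\ge t+h_*}a_\ell\,\alpha_\nu(\log p_\ell-t).
\]
Testing \eqref{eq:Gvar} with $\alpha_\nu(\cdot+h_*)$, the left side of (i) is at least $(1-\delta)\,\cG(\mu^{t+h_*})$. Now apply \eqref{eq:Gprop}.

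\step{A slowly varying weight.} In low dimension $P_\ell$ takes substantial negative values at $r\asymp1/p_\ell$. For (ii) we therefore spread $\nu$ over many scales. Assume $\cG<\infty$, let $\alpha$ be optimal with $\alpha(0)=0$, and put
\[
\eta:=\frac\delta{2t+2},\qquad\beta:=\min(1/\alpha,\sigma),\qquad\frac1{\tilde\alpha(h)}:=\sup_{0\le h'\le h}e^{-\eta(h-h')}\beta(h').
\]
Since $\beta$ is nonincreasing and $\beta(0)=\sigma$,
\begin{equation}\label{eq:slow}
\tilde\alpha(0)=1/\sigma,\qquad\tilde\alpha\le\alpha+1/\sigma,\qquad\tilde\alpha(h)\le\tilde\alpha(h+x)\le e^{\eta x}\tilde\alpha(h)\quad(x\ge0).
\end{equation}
For $0<y<\sigma$, the set $\{\beta>y\}$ is an interval with endpoints $0$ and $h_y$. Thus $1/\tilde\alpha(h)\le\int_0^\sigma\min(1,e^{-\eta(h-h_y)})\dd y$, and integration in $h$ gives
\[
\int_0^\infty\frac{\mathrm dh}{\tilde\alpha}\le\int_0^\infty\frac{\mathrm dh}\alpha+\frac\sigma\eta .
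\]
Define $\nu$ by $\nu([e^{-h},1])=\tilde\alpha(h)$. Then $\int r\dd\nu<\infty$, as $\eta\le1/2$. Also $\chi_\nu(e^{-h})\ge e^{-h}\tilde\alpha(h)$, so $\int_0^1\mathrm du/\chi_\nu\le\int_0^\infty\mathrm dh/\tilde\alpha$.

\step{Proof of (ii).} Let $f(x)=\min(x,2)$ for $x<\kappa$, and $f(x)=1+\delta$ for $x\ge\kappa$. By Lemma~\ref{lem:geg}(i) and (ii), both $D(r)$ and $\widehat D(r)$ are at most $\sum_\ell a_\ell f(p_\ell r)$ on $(0,1]$. Fix $p=e^h\ge1$, and split $\int f(pr)\,\nu(\mathrm dr)$ into three ranges, using \eqref{eq:slow}.
\begin{itemize}
\item[--] The range $pr\ge\kappa$ contributes at most $(1+\delta)\tilde\alpha(h)$.
\item[--] The range $1\le pr<\kappa$ contributes at most $2(\tilde\alpha(h)-\tilde\alpha(h-t))\le2\eta t\,\tilde\alpha(h)$ if $h\ge t$. If $h<t$, it contributes at most $2\tilde\alpha(h)\le2e^{\eta t}/\sigma\le4/\sigma$.
\item[--] The range $pr<1$ contributes at most $\int_0^\infty e^{-x}(\tilde\alpha(h+x)-\tilde\alpha(h))\dd x\le2\eta\,\tilde\alpha(h)$.
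\end{itemize}
The total is at most $(1+2\delta)\tilde\alpha(h)+4/\sigma\le(1+2\delta)\alpha(h)+7/\sigma$. Integrating against $\mu$, the cost of $\nu$ in \eqref{eq:P} is at most $(1+2\delta)\cG+\frac12(7+1/\eta)\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spec}]
Combine Proposition~\ref{prop:up} for large $B$ with Propositions~\ref{prop:low} and~\ref{prop:P}, applied with $\delta/2$ and $u_*=1$.
\end{proof}

We choose $K_\delta$ so that the upper bound of Theorem~\ref{thm:spec} also holds for $\cP(\widehat D)$. From now on $C$ denotes absolute constants. Taking $\delta=1/2$ and using $\sigma\le\sqrt{10}\,\cP(D)$,
\begin{equation}\label{eq:crude}
n^{-1/2}\E\sup X+\cP(\widehat D)\le C(\cG+\sigma),\qquad\cG+\sigma\le C\,\cP(D).
\end{equation}

\section{The spectral splitting and the proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Bounded degrees}

\begin{lemma}[Uniformity in bounded degree]\label{lem:top}
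For every integer $L$ and $\varepsilon>0$ there is $n_2(L,\varepsilon)$ with the following property. If $n\ge n_2$, $\sigma\le1$, $a_\ell=0$ for $\ell>L$, and $\xi(q)=\sum_\ell a_\ell q^\ell$, then
\[
(1-\varepsilon)D_\xi\le D\le(1+\varepsilon)D_\xi\ \text{ on }(0,1],\qquad\big|n^{-1/2}\E\sup X-\cP(D_\xi)\big|\le\varepsilon .
\]
\end{lemma}

\begin{proof}
The recurrence $(\ell+n-1)P_{\ell+1}=(2\ell+n-1)qP_\ell-\ell P_{\ell-1}$ shows that $P_\ell(q)\to q^\ell$ coefficientwise as $n\to\infty$. Both polynomials equal $1$ at $q=1$. Hence there is $\eta_n\to0$ with
\[
|P_\ell(q)-q^\ell|\le\eta_n(1-q)\qquad(q\in[-1,1],\ \ell\le L).
\]
Since $1-(1-r)^\ell\ge r$ on $(0,1]$, the first claim follows.

If two variograms differ by at most $\eta r$ on $[0,2]$, the expected suprema differ by at most $\sqrt{\eta(n+1)}$. Indeed, add an independent linear field $\sqrt\eta\,\langle g,\cdot\rangle$ to either field and apply the Sudakov--Fernique inequality. Therefore
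\[
\big|\E\sup X-\E\sup Y_n\big|\le\sqrt{\eta_n(n+1)},
\]
with $Y_n$ as in Theorem~\ref{thm:parisi}. As $1-q^\ell\le\ell(1-q)$ on $[-1,1]$, the same remark shows that the functions $(a_\ell)\mapsto n^{-1/2}\E\sup Y_n$ are equicontinuous. The convergence in Theorem~\ref{thm:parisi} is thus uniform on the compact set $\{a_\ell\ge0,\ \sum_{\ell\le L}a_\ell\le1\}$.
\end{proof}

\subsection{Additivity across an inactive band}

\begin{proposition}[High dimension]\label{prop:high}
For every $\varepsilon\in(0,1/2)$ there is $n_0(\varepsilon)$ such that, for all $n\ge n_0$ and every field with $\cG<\infty$,
\[
\big|n^{-1/2}\E\sup X-\cP(D)\big|\le C\varepsilon(\cG+\sigma).
\]
\end{proposition}

\begin{proof}
Normalize $\sigma=1$, and put $\kappa=\kappa(\varepsilon)$ and $\cG_0:=K_\varepsilon/\varepsilon$. If $\cG\ge\cG_0$, Theorem~\ref{thm:spec} gives the claim. Assume $\cG<\cG_0$.

\step{Choice of the band.} Put $I:=\lceil3\cG_0/\varepsilon\rceil$ and
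\[
K(h):=K_\varepsilon+\sqrt{h+\log(\kappa/\varepsilon^2)}+\sqrt{2h+2\log(16/\varepsilon)} .
\]
Define numbers that depend only on $\varepsilon$ by
\[
h_1:=(\cG_0/\varepsilon)^2,\qquad h_{i+1}:=\max\big(2h_i,\ \log(2\kappa),\ (\cG_0K(h_i)/\varepsilon)^2\big).
\]
Let $\alpha$ be optimal for $\mu$. Test the restriction of $\mu$ to $S_i:=[h_i,h_{i+1})$ with the function equal to $\alpha(\max(h,h_i))$ for $h<h_{i+1}$, and to $\infty$ afterwards. Since $h_i/\alpha(h_i)\le2\int_{h_i/2}^{h_i}\mathrm dh/\alpha$,
\[
\cG(\mu|_{S_i})\le\frac12\Big(\int_{S_i}\alpha\dd\mu+\int_{S_i}\frac{\mathrm dh}\alpha\Big)+\int_{h_i/2}^{h_i}\frac{\mathrm dh}\alpha .
\]
The $S_i$ are disjoint, and so are the intervals $[h_i/2,h_i)$. The sum over $i\le I$ is therefore at most $3\cG$, and some $i\le I$ has $\cG(\mu|_{S_i})\le\varepsilon$. Fix this $i$.

Write $X=X_1+X_2+X_3$, where the three independent fields collect the harmonics with $\log p_\ell$ in $[0,h_i)$, $S_i$ and $[h_{i+1},\infty)$. Denote their parameters by $D_j,\widehat D_j,\sigma_j,\cG_j$, and put $E_j:=n^{-1/2}\E\sup X_j$. By \eqref{eq:Gprop},
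\begin{equation}\label{eq:small}
\cG_2\le\varepsilon,\qquad\sigma_2\le\varepsilon,\qquad\sigma_3K(h_i)\le\varepsilon .
\end{equation}

\step{The three parts.} The degrees in $X_1$ are smaller than $L:=e^{h_i}\le e^{h_I}$. Take
\[
n_0:=\max\big(n_1(\varepsilon),\,n_2(\lceil e^{h_I}\rceil,\varepsilon)\big).
\]
Let $\xi$ be the polynomial attached to $X_1$ in Lemma~\ref{lem:top}, and put $T:=\cP(D_\xi)$. That lemma, Theorem~\ref{thm:spec}, \eqref{eq:crude} and \eqref{eq:small} give
\begin{equation}\label{eq:parts}
\begin{gathered}
|E_1-T|\le\varepsilon,\qquad T\le C(\cG+1),\qquad E_2+\cP(\widehat D_2)\le C\varepsilon,\\
|E_3-\cG_3|\le\varepsilon(\cG+1),\qquad\cP(\widehat D_3)\le\cG_3+\varepsilon(\cG+1).
\end{gathered}
\end{equation}
We show that both $n^{-1/2}\E\sup X$ and $\cP(D)$ are within $C\varepsilon(\cG+1)$ of $T+\cG_3$.

\step{The supremum.} The upper bound follows from $n^{-1/2}\E\sup X\le E_1+E_2+E_3$.

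For the lower bound, Jensen's inequality allows us to drop $X_2$. Let $t_*$ be a measurable maximizer of $X_1$, and let $C_*$ be the cap of radius $\varepsilon/L$ around it. On great circles, $X_1$ is a trigonometric polynomial of degree at most $L$. Bernstein's inequality thus gives
\[
X_1\ge\sup X_1-\varepsilon\sup|X_1|\qquad\text{on }C_* .
\]
As $X_1$ has zero average, $\sup|X_1|\le\sup X_1+\sup(-X_1)$, so $\E\sup|X_1|\le2\,\E\sup X_1$.

The field $X_3$ is isotropic and independent of $t_*$, so $\sup_{C_*}X_3$ has the same law as its supremum over a fixed cap of radius $\varepsilon/L$. By Lemma~\ref{lem:caps}, at most $(16L/\varepsilon)^n$ such caps cover the sphere. Then \eqref{eq:conc}, optimized in $\lambda$, and \eqref{eq:small} give
\[
\E\sup X_3\le\E\sup_{C_*}X_3+\sigma_3\sqrt{2n\log(16L/\varepsilon)}\le\E\sup_{C_*}X_3+\varepsilon\sqrt n .
\]
Hence $n^{-1/2}\E\sup X\ge(1-2\varepsilon)E_1+E_3-\varepsilon$, and \eqref{eq:parts} applies.

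\step{The functional, from above.} By Lemma~\ref{lem:top} and Lemma~\ref{lem:geg}(i) and (iv),
\[
D\le(1+\varepsilon)D_\xi+2\widehat D_2+(1+\varepsilon)\widehat D_3\qquad\text{on }(0,1].
\]
Monotonicity of $\cP$ and the subadditivity in Lemma~\ref{lem:concave} give
\[
\cP(D)\le\sqrt{1+\varepsilon}\,T+\sqrt2\,\cP(\widehat D_2)+\sqrt{1+\varepsilon}\,\cP(\widehat D_3)\le T+\cG_3+C\varepsilon(\cG+1).
\]

\step{The functional, from below.} Put $u_*:=\varepsilon^2/L$, and fix $\nu$. Its cost in \eqref{eq:P} is at least $Q_1+Q_3$, where
\[
Q_1:=\frac12\Big(\int D_1\dd\nu+\int_{u_*}^1\frac{\mathrm du}{\chi_\nu}\Big),\qquad Q_3:=\frac12\Big(\int D_3\dd\nu+\int_0^{u_*}\frac{\mathrm du}{\chi_\nu}\Big).
\]
Proposition~\ref{prop:P}(i) and \eqref{eq:small} give $Q_3\ge(1-\varepsilon)\cG_3-\varepsilon$.

Next, test \eqref{eq:Pconc} for $D_\xi$ with $\chi_\nu+c$, where $c=\varepsilon/L$. The mass of $\varrho_\xi$ is $\xi'(1)\le L$, so
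\[
T\le\frac12\Big(\int D_\xi\dd\nu+cL+\int_{u_*}^1\frac{\mathrm du}{\chi_\nu}+\frac{u_*}c\Big)\le\frac{Q_1}{1-\varepsilon}+\varepsilon .
\]
Taking the infimum over $\nu$ gives $\cP(D)\ge(1-\varepsilon)(T+\cG_3)-2\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\cG=\infty$, then $\E\sup X=\cP(D)=\infty$ by Theorem~\ref{thm:spec}. Let $\cG<\infty$ and $\varepsilon<1/2$. For $n\ge n_0(\varepsilon)$, Proposition~\ref{prop:high} and \eqref{eq:crude} give
\[
\big|\E\sup X-\sqrt n\,\cP(D)\big|\le C\varepsilon\sqrt n\,\cP(D).
\]
For $n<n_0(\varepsilon)$, Theorem~\ref{thm:spec} and \eqref{eq:crude} bound the same difference by
\[
2\sqrt n\,(\varepsilon\cG+K_\varepsilon\sigma)\le C\varepsilon\sqrt n\,\cP(D)+2\sqrt{n_0}\,K_\varepsilon\sigma .
\]
Since $C$ is absolute and $\varepsilon$ is arbitrary, the theorem follows.
\end{proof}

\section{Three families of fields}\label{sec:ex}

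Put $E_0(k):=\cP\big(r\mapsto1-(1-r)^k\big)$. For $k\ge3$ this is the ground-state energy of \cite{ABC}; see \cite{CS}. The equivalents below hold along any sequence of parameters with the stated property.

\begin{corollary}[Explicit equivalents]
\leavevmode
\begin{itemize}
\item[(i)] For the KSS field of degree $k$, $\E\sup X\sim\sqrt n\,E_0(k)$ as $n+k\to\infty$.
\item[(ii)] For the unit-variance spherical harmonic of degree $\ell$,
\[
\E\sup X\sim\sqrt{n\log\big(\ell(\ell+n-1)/n\big)}\qquad\text{as }\ell\to\infty,
\]
uniformly in $n\ge2$. For fixed $\ell$ and $n\to\infty$, $\E\sup X\sim\sqrt n\,E_0(\ell)$.
\item[(iii)] Let $H\in(0,1)$ and $\E(X(s)-X(t))^2=|s-t|^{2H}$. As $n/H\to\infty$,
\[
\E\sup_{\Sph^n}X\sim c(H)\sqrt n,\qquad c(H)^2=\frac{2^{H-1}\,(2-H)^{2-H}}{H\,(1-H)^{1-H}} .
\]
In particular $c(1/2)=(27/2)^{1/4}$.
\end{itemize}
\end{corollary}

\begin{proof}
\step{Proof of (i).} Here $\sigma\le1$, and $D(r)\ge(1-e^{-1})\min(1,kr)$ on $(0,1]$. With $\alpha_\nu$ as in Proposition~\ref{prop:P},
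\[
\int\min(1,kr)\dd\nu=\alpha_\nu(\log k),\qquad\int_0^1\frac{\mathrm du}{\chi_\nu}\ge\frac{\log k}{\alpha_\nu(\log k)} .
\]
Hence $E_0(k)^2\ge(1-e^{-1})\log k$. Also $E_0(k)\ge1$, since $D(r)\ge r$. So $\sqrt n\,E_0(k)\to\infty$, and Theorem~\ref{thm:main} applies.

\step{Proof of (ii).} Here $\cG=\sqrt{\log p_\ell}$. Apply Theorem~\ref{thm:spec} for the first claim, and Lemma~\ref{lem:top} for the second.

\step{Proof of (iii).} Here $D(r)=2^{H-1}r^H$ and $\sigma^2\le2$. For the function $r^H$, the measure in Lemma~\ref{lem:concave} is $\varrho=\omega(u)\dd u+H\delta_1$, with $\omega(u)=H(1-H)u^{H-2}$. Put
\[
u_0:=\frac{1-H}{2-H},\qquad\tilde\omega(u):=\omega(\min(u,u_0)).
\]
The measures $\varrho$ and $\tilde\omega\dd u$ agree on $(0,u_0)$, and both give mass $Hu_0^{H-1}$ to $[u_0,1]$. Their difference $\varrho-\tilde\omega\dd u$ is negative except for the atom at $1$. Hence $\int\chi\dd\varrho\ge\int\chi\tilde\omega$ for nondecreasing $\chi$, and the cost in \eqref{eq:Pconc} is at least $\int_0^1\sqrt{\tilde\omega}$.

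Equality holds for $\chi=\tilde\omega^{-1/2}$, which belongs to $\mathcal C$ and is constant on $[u_0,1]$. Therefore
\[
\cP(r^H)=\int_0^1\sqrt{\tilde\omega}=\frac{(2-H)\,u_0^{H/2}}{\sqrt{H(1-H)}},\qquad\text{so that}\quad\cP(D)=c(H).
\]
Finally $c(H)^2\ge1/(2H)$, so $\sqrt n\,c(H)\to\infty$ and Theorem~\ref{thm:main} applies.
\end{proof}

\appendix
\section{Technical lemmas}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:geg}]
Put $y(\theta):=P_\ell(\cos\theta)$ and $r=1-\cos\theta$. On $[0,\pi/2]$ we have $4\theta^2/\pi^2\le r\le\theta^2/2$. The triangle inequality in $L^2$, for the harmonic along a great circle, gives for every integer $j\ge1$
\begin{equation}\label{eq:tri}
1-y(j\theta)\le j^2\big(1-y(\theta)\big).
\end{equation}

\step{Proof of (i).} The polynomial $P_\ell'/p$ is the normalized Gegenbauer polynomial of degree $\ell-1$ of $\Sph^{n+2}$. So $|P_\ell'|\le p$ on $[-1,1]$. Together with $|P_\ell|\le1$ this gives the upper bound.

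Laplace's formula \cite{Sze} reads $y(\theta)=\E(\cos\theta+\mathrm iU\sin\theta)^\ell$, where $U$ is a coordinate of a uniform point of $\Sph^{n-1}$. Since $\E U^2=1/n$, for $\theta\in[\pi/4,\pi/2]$,
\[
|y(\theta)|\le\big(1-(1-1/n)\sin^2\theta\big)^{1/2}\le\sqrt3/2 .
\]
So $1-y\ge1/8$ there. For $\theta<\pi/4$, choose $j$ with $j\theta\in[\pi/4,\pi/2]$. Then \eqref{eq:tri} gives $1-y(\theta)\ge\theta^2/(2\pi^2)\ge r/10$.

\step{Proof of (ii).} With $w:=(n-1)\cot\theta$ and $\lambda:=np$, we have $y''+wy'+\lambda y=0$. Sonin's function $F:=y^2+y'^2/\lambda$ satisfies $F(0)=1$ and $F'=-2wy'^2/\lambda$. It is thus nonincreasing on $[0,\pi/2]$. As $w\ge\pi/(4\theta)$ on $(0,\pi/4]$,
\[
\int_0^{\pi/4}\frac{y'^2}{\lambda\theta}\dd\theta\le\frac2\pi .
\]
The differential equation also gives
\[
\frac{y^2}\theta=\frac{y'^2}{\lambda\theta}-\psi\,yy'-\Big(\frac{yy'}{\lambda\theta}\Big)',\qquad\psi:=\frac{1+\theta w}{\lambda\theta^2}.
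\]
Integrate over $[\theta_0,\theta_1]$, where $\theta_0:=p^{-1/2}<\theta_1\le\pi/4$. On this interval $\psi$ is positive, decreasing and at most $1/(p\theta^2)\le1$. Integration by parts then gives $-\int\psi yy'\le1/2$. Each boundary value of $|yy'|/(\lambda\theta)$ is at most $F/(2\sqrt\lambda\,\theta_0)\le1/(2\sqrt n)$. Therefore
\[
F(\theta_1)\log(\theta_1\sqrt p)\le\int_{\theta_0}^{\theta_1}\frac F\theta\dd\theta\le\frac4\pi+\frac12+\frac1{\sqrt2}<3 .
\]
Let $\kappa_0\ge2$ and $\kappa_0/p\le r\le1$. Then $\theta_1:=\min(\theta,\pi/4)$ satisfies $\theta_1\sqrt p\ge\pi\sqrt{\kappa_0}/4>1$, so
\[
y(\theta)^2\le F(\theta_1)\le\frac3{\log(\pi\sqrt{\kappa_0}/4)} .
\]
Choose $\kappa_0$ so that the right side is at most $\delta^2$, and put $\kappa:=5\kappa_0$.

\step{Proof of (iii).} Let $r_*:=\kappa_0/p\le1/5$, and let $\theta_*\le\pi/4$ be the corresponding angle. For $r\ge r_*$, the previous step gives $1-y\ge1-\delta$. For $r<r_*$, choose $j$ with $j\theta\in[\theta_*,2\theta_*]$. By \eqref{eq:tri},
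\[
1-y(\theta)\ge(1-\delta)\frac{\theta^2}{4\theta_*^2}\ge(1-\delta)\frac{2r}{\pi^2r_*}\ge(1-\delta)\frac{pr}\kappa .
\]

\step{Proof of (iv).} By (ii), it suffices to show that $y>0$ for $r\le\kappa/p\le1/2$. In this range $\cot\theta\ge\sqrt{p/(8\kappa)}$. Hence $w>2\sqrt\lambda$ as soon as $(n-1)/\sqrt n>2\sqrt{8\kappa}$, which defines $n_1$.

As long as $y>0$, the function $z:=-y'/y$ solves $z'=z^2-wz+\lambda$, with $z(0)=0$. Since $z'<0$ wherever $z=\sqrt\lambda$, it stays below $\sqrt\lambda$. So $y(\theta)\ge e^{-\sqrt\lambda\,\theta}$, and $y$ cannot vanish in this range.
\end{proof}

\begin{lemma}[Covering and packing of caps]\label{lem:caps}
Let $0<\rho'\le\min(\rho,1)$. A cap of radius $\rho\le\pi$ is covered by at most $(5\rho/\rho')^n$ caps of radius $\rho'$. If $\rho\le\pi/2$, it contains at least $(\rho/(2\rho'))^n$ points at mutual distance at least $\rho'$.
\end{lemma}

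\begin{proof}
Up to a common factor, the volume of a cap of radius $x$ is at most $x^n$, and it is at least $(2x/\pi)^n$ when $x\le\pi/2$. Take a maximal $\rho'$-separated subset of the cap. The caps of radius $\rho'$ around its points cover the cap, which gives the lower bound on its size. The caps of radius $\rho'/2$ around its points have disjoint interiors and lie in a cap of radius $3\rho/2$, which gives the upper bound.
\end{proof}

\end{document}
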